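\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Ham}{\mathrm{Ham}}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\title{Lens decompositions and ellipsoid packings.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every compact connected symplectic manifold, of any dimension and with or without boundary, is filled by one symplectic ellipsoid up to an arbitrarily small volume. Packing stability follows for all these manifolds. The main tool is a decomposition into subgraphs of Hamiltonians, between which small amounts of volume can be exchanged.
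\end{abstract}

\section{Introduction.}

A symplectic manifold has a \emph{full packing} by a family of ellipsoids if the family has the same volume as the manifold, and embeds into it once shrunk by any factor $\lambda<1$. For closed manifolds with rational symplectic class, Donaldson's hypersurfaces \cite{Do} and Biran's decomposition \cite{Bi2} provide a full packing by one ellipsoid \cite{Op1,BH2}. For irrational classes, Opshtein \cite{Op2} used singular polarizations to pack every closed $4$-manifold $M$ by at most $\dim H^2(M,\R)$ ellipsoids. Buse, Hind and Opshtein conjectured that one is enough \cite{BHO}. Edtmair \cite{Ed1} proved this, for all compact connected $4$-manifolds with smooth boundary. In higher dimensions, the irrational case was known for special manifolds such as K\"ahler tori \cite{EV}, and even the weaker property of ball packing stability was open in general \cite[\S1.1]{Ed1}. We remove the restriction on the dimension.

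\begin{thm}\label{main}
Let $(M,\om)$ be a compact connected symplectic manifold of dimension $2n$, possibly with smooth boundary. Then $M$ has a full packing by one ellipsoid. Precisely, there are $\eps,A>0$ with $\eps^{n-1}A=\int_M\om^n$ such that $\lambda E(\eps,\dots,\eps,A)$ embeds symplectically into the interior of $M$ for every $\lambda<1$.
\end{thm}

The conclusion fails for some open manifolds of finite volume \cite{CH}, and for some domains whose boundary is $C^{1,\alpha}$ for all $\alpha<1$ \cite[Theorem C]{Ed1}. Together with a result of Buse and Hind, the theorem shows that \emph{every} thin enough ellipsoid of the right volume packs $M$ fully, and so do $k$ equal balls for all large $k$ (corollary \ref{stab}). Our proof gives no estimate for $\eps$, and we do not claim that the open ellipsoid with $\lambda=1$ embeds.

The proof rests on two results. In Darboux coordinates $(s,t,x)\in\R^2\times\R^{2n-2}$, call \emph{lens} the closure of a region $\{f(t,x)<s<g(t,x)\}$, where $f\le g$ are smooth and agree outside a compact set.

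\begin{thm}\label{lenses}
A compact connected symplectic manifold of dimension at least $4$ and Euler characteristic zero is a union of finitely many lenses with disjoint interiors.
\end{thm}

A lens has a cusp along its edge, and we cannot pack it on its own. We can do so once it is thickened, however slightly.

\begin{thm}\label{subgraph}
Let $H\geq 0$ be a compactly supported Hamiltonian on the open unit cube $Q\subset\R^{2n-2}$, and let $c>0$. The domain $\{0<s<c+H(t,x),\ 0<t<1,\ x\in Q\}$ has a full packing by finitely many ellipsoids.
\end{thm}

To prove theorem \ref{main}, we let each lens borrow its thickening from its neighbours. We then make all the resulting ellipsoids equally thin and join them.

Three ideas come from Edtmair's work in dimension four \cite{Ed1}: a subgraph depends essentially on the time-one map only, Banyaga's theorem can be used to cut it into standard pieces, and thin ellipsoids can be joined by ribbons. He also proves in \cite{Ed2} a stronger form of lemma \ref{baire}, and a perfectness result on manifolds with boundary related to lemma \ref{crease}; we prove directly the weaker statements that we need. The twisted products of paragraph \ref{tents} go back to \cite{Op1} and to the suspension of \cite{BH1}. Lemma \ref{fan} is a relative version of the packing of $B(2)$ by $E(1,4)$ from \cite{Op1,Op2}, and our layerings resemble Ishii's flow-spines \cite{Is}. Commutators also appear in the recent solution of the ball packing problem for balls of dimension at least six \cite{OAI}, which we do not use.

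Section \ref{examples} sets up a calculus of subgraphs and applies it to two examples. Section \ref{cutting} proves theorem \ref{subgraph}, and section \ref{joining} explains how to join ellipsoids. We prove theorem \ref{lenses} in section \ref{lenssec} and theorem \ref{main} in section \ref{proofsec}. The last section deals with packing stability.

\paragraph{Notations :} The case $n=1$ follows from Moser's theorem, so we assume $m:=n-1\geq1$.
\begin{itemize}
\item[-] On $\C^m$ we put $y_j=\pi|x_j|^2$, $y=\sum y_j$ and $\om_0=\sum dy_j\wedge d\theta_j$, with angles in $\R/\Z$. A function of the $y_j$ is \emph{toric}.
\item[-] $E=E(b_1,\dots,b_m)$ is the set where $\beta_E:=1-\sum y_j/b_j$ is positive, and $\lambda E=E(\lambda b_1,\dots,\lambda b_m)$. For the ball $B(r)$ we write $\beta_r$. Removing the coordinate hyperplanes from $B(r)$ leaves $B^*(r)$. The sizes of the balls and polydiscs that we choose are dyadic rationals.
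\item[-] $\Ham(U)$ is the group of compactly supported Hamiltonian diffeomorphisms of $U$. The flow of $h$ is $\phi_h^t$, and $\phi_h=\phi^1_h$. The Hamiltonian $f\#g=f+g\circ(\phi_f^t)^{-1}$ generates $\phi_f^t\phi_g^t$. The norm $\|\cdot\|$ is the uniform norm.
\item[-] $\R^2\times\C^m$ carries the form $ds\wedge dt+\om_0$. Signs are chosen so that the map
\begin{equation}\label{straight}
\Theta_f(s,t,x)=\big(s+f(t,\phi_f^t x),\,t,\,\phi_f^t x\big)
\end{equation}
is symplectic. It identifies the subgraph of $(g-f)\circ\phi_f^t$ with the region between the graphs of $f$ and $g$.
\end{itemize}

\section{Subgraphs and two easy examples.}\label{examples}

\subsection{Comparison of subgraphs.}

Fix a ball or a polydisc $U\subset \C^m$, the \emph{cross-section}. A \emph{profile} is a bounded lower semicontinuous function $G\geq0$ on $(0,1)\times U$. Its mass $|G|=\int G$ is the volume of its subgraph $\{0<s<G\}$. Functions defined on a part of $U$ are extended by zero, and are set to zero on the hypersurfaces where they jump. Thus $c_X$ denotes the constant $c$ on $X$. The concatenation $G*G'$ runs $G$, then $G'$, each at double speed.

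A profile is \emph{smooth} if it is $C^\infty$ with compact support. A smooth profile $g$ is an \emph{approximant} of $G$, written $g\ll G$, if $g<G$ on the support of $g$. We write $g\sim g'$ if $g$ and $g'$ are joined by a smooth path of smooth profiles with the same time-one map. We write $g\succcurlyeq g'$ if one passes from $g$ to $g'$ by finitely many such equivalences and pointwise decreases.

\begin{lemma}\label{calc}
\begin{itemize}
\item[i)] If $g\succcurlyeq g'$, there is a compact set $C\subset(0,1)\times U$ with the following property. For every $\delta>0$, some symplectomorphism of $\R\times(0,1)\times U$ maps $\{s<g'+\delta\}$ into $\{s<g+\delta\}$, and is the identity on $\{s\leq-\delta\}$ and outside $\R\times C$.
\item[ii)] For smooth profiles, $f\#g\sim g*f\sim f*(g\circ\phi_f^{-1})$. In particular $f+g\sim(g\circ\phi_f^t)*f$.
\end{itemize}
\end{lemma}
\begin{proof}
i) It suffices to treat a path $g_\mu$ with constant time-one map. The isotopy $\Theta_{g_\mu}\Theta_{g_0}^{-1}$ carries the graph of $g_0+a$ to that of $g_\mu+a$ for all constants $a$. It preserves $t$ and is the identity near $t=0$ and $t=1$, so it is generated by compactly supported functions of $(t,x)$. Multiply them by a function of $s$ equal to $0$ for $s\leq-\delta$ and to $1$ for $s\geq-\delta/2$.

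ii) The paths $\phi_f^{a(t)}\phi_g^{b(t)}$, with $a,b$ non-decreasing from $0$ to $1$, are generated by non-negative Hamiltonians. Interpolate between $a=b=t$ and the two choices where one of $a,b$ runs before the other.
\end{proof}

So summands can be separated, and factors permuted, at the price of composing one of them with the flow of the other. There is no price if both are toric, or if one is constant in $x$ on the projection of the support of the other.

\begin{definition}
We write $G\succeq G_1*\dots*G_k$ if $|G|=\sum|G_i|$ and if, for all approximants $g_i\ll G_i$, there is $g\ll G$ with $g\succcurlyeq g_1*\dots*g_k$. A factor is written $G_i^\bullet$ if $g_i$ may be replaced here by $g_i\circ\psi_i$, for some $\psi_i\in\Ham(U)$ depending on the approximants.
\end{definition}

This relation is transitive. The maps $\psi_i$ will degenerate as the approximants improve. What matters is that the list $G_1,\dots,G_k$ is fixed.

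\subsection{Tents.}\label{tents}

Let $(N,d\alpha)$ be an exact symplectic manifold and let $w>0$ be a toric function on an ellipsoid $E$. The \emph{twisted product} $N\ltimes_wE$ is $N\times E$ with the symplectic form $d(w\alpha)+\om_0$. An exact embedding $\psi:N\to N'$, with $\psi^*\alpha'=\alpha+dS$, lifts to the symplectic embedding
\begin{equation}\label{lift}
N\ltimes_wE\longrightarrow N'\ltimes_wE,\qquad (p,x)\longmapsto\big(\psi(p),\phi_w^{S(p)}x\big).
\end{equation}
Indeed $\om_0$ pulls back to $\om_0+dS\wedge dw$, and the last term cancels $d(w\,dS)$.

We omit $w$ when $w=\beta_E$. Then $N\ltimes E$ has the primitive $\beta_E\alpha+\sum y_jd\theta_j$. Multiplying the relevant coordinates by $\sqrt{\beta}$ gives the identifications
\begin{equation}\label{susp}
B^2(a)\ltimes E(b)=E(a,b),\qquad \big(N\ltimes E(b)\big)\ltimes E(b')=N\ltimes E(b,b').
\end{equation}
Finally $(s,t,x)\mapsto(\beta_E s,t,x)$ identifies $(\R^2,s\,dt)\ltimes E$ with $\R^2\times E$.

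The profile $a\beta_r$ is called a \emph{tent}. Its subgraph is the twisted product of a rectangle of area $a$ with $B(r)$, hence is the ellipsoid $E(r,\dots,r,a)$.

\subsection{Piecewise affine profiles.}\label{affine}

We recall Traynor's embedding \cite{Tr}, see also \cite{Sc1}. The closed disc of area $r-\delta$ embeds into the rectangle $(y,\theta)\in(0,r)\times(0,1)$, preserving area, in such a way that $y\leq\pi|x|^2+\delta$. One sends the circle of area $a$ to a rounded rectangle close to $\partial([0,a]\times[0,1])$. As $\delta\to0$, these maps can be taken to converge to polar coordinates on the compact subsets of the slit disc. Let $\Delta(r)$ be the open simplex $\{y_j>0,\ y<r\}$. Products of these maps carry any approximant of the tent $a\beta_r$ to an approximant of the profile $a\beta_r$ on $\Delta(r)\times(0,1)^m$.

A profile is \emph{simple} if it is the restriction of a tent to $B^*(r)=\Delta(r)\times\T^m$, transported by a symplectic embedding $B^*(r)\to U$. It is \emph{reducible} if it is $\succeq T_1^\bullet*\dots*T_k^\bullet$ with $T_i$ simple. It is \emph{elementary} if it is toric, independent of $t$, and affine on each simplex cut out by the hyperplanes $y_i+y_{i+1}+\dots+y_j\in\ell\Z$, for some dyadic $\ell$.

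\begin{lemma}\label{elem}
An elementary profile is $\succeq T_1*\dots*T_k$, with $T_i$ simple.
\end{lemma}
\begin{proof}
On each simplex $\Delta$, the profile is a non-negative combination of the barycentric coordinates. All these terms are toric, so lemma \ref{calc} separates them. The simplices are unimodular up to the factor $\ell$. Hence an integral affine map identifies $\Delta\times\T^m$, with any barycentric coordinate, with $B^*(\ell)$ and $\beta_\ell$.
\end{proof}

\section{Cutting subgraphs into tents.}\label{cutting}

In this section the cross-section is a polydisc $P$, Hamiltonians are compactly supported in $P$, and $c$ stands for $c_P$. To approximate $c+h$, we lower $c$ slightly, multiply it by a cut-off equal to $1$ on a large compact set, and reparametrize $h$ so that it vanishes near $t=0,1$. The cut-off constant commutes with the other Hamiltonians in play, and we leave these operations implicit. Once an approximant is given, a small enough uniform error on $h$ is harmless.

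\subsection{Commutators.}

We use Banyaga's theorem \cite{Ba} in the following form. If $U$ is an open box in $\R^{2m}$ and $\int_0^1\!\int_U h=0$, then $\phi_h$ is a product of commutators in $\Ham(U)$.

Say that $\psi$ is \emph{nearly} a product of $k$ commutators if, for every $\delta>0$, it is the composition of such a product with some $\phi_e$, $\|e\|<\delta$. This notion behaves well under products, inverses and conjugation.

\begin{lemma}\label{baire}
Let $C$ be a compact subset of an open box $U$. There is $k$ such that, for every $C^\infty$-small $h$ supported in $C$ with $\iint h=0$, the map $\phi_h$ is nearly a product of $k$ commutators in $\Ham(U)$.
\end{lemma}
\begin{proof}
The Hamiltonians supported in $C$ with $\iint h=0$ form a Fr\'echet space. Let $A_k$ be the set of those for which $\phi_h$ is nearly a product of $k$ commutators. These sets are closed, and they cover the space by Banyaga's theorem. By Baire's theorem some $A_k$ has an interior point $h_0$. For $h$ small, $h_0\#h\in A_k$, so $\phi_h=\phi_{h_0}^{-1}\phi_{h_0\#h}$ is nearly a product of $2k$ commutators.
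\end{proof}

Let $R_\sigma$ be the rotation of $P$ generated by $\sigma y_1$. A commutator $[f,g]$ has \emph{size} $\sigma$ if the union of the supports of $f$ and $g$ is displaced by a conjugate of $R_\sigma$ under $\Ham(P)$.

\begin{lemma}\label{exchange}
Assume that $\phi_{h'}^{-1}\phi_h$ is nearly a product of $k$ commutators of size $\sigma$, and that $\|h\|$, $\|h'\|$ and $k\|\sigma y_1\|$ are at most $c/50$. Then
$$c+h\ \succeq\ \Big(\frac c2+h'\Big)*\Big(\frac c{8k}\pm\sigma y_1\Big)^\bullet*\dots*\Big(\frac c{8k}\pm\sigma y_1\Big)^\bullet,$$
with $2k$ factors of each sign.
\end{lemma}
\begin{proof}
If $\rho$ displaces the supports of $f$ and $g$, then $[f,g]=[f,[g,\rho]]$ is a product of two conjugates of $\rho$ and two of $\rho^{-1}$. This is the usual displacement trick, see \cite{BIP}. We take for $\rho$ a conjugate of $R_\sigma$, cut off very near $\partial P$. Run $h'$ during half of the time, and each of the $4k$ conjugates during a time $1/8k$. After an arbitrarily small correction, this gives $h''$ with $\phi_{h''}=\phi_h$ and $\|h''\|\leq c/5$. Up to this correction, $c+h''$ is the required concatenation.

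Write $h=h''\#L$. Then $L$ generates a loop, and $\|L\|\leq 2c/5$. The Hamiltonians $L_\mu=\mu^2L(t,x/\mu)$, $0<\mu\leq1$, also generate loops, and $c+h''\#L_\mu>0$. Hence $c+h\sim c+h''\#L_\mu$, and $L_\mu\to0$ uniformly. The masses agree because $\phi_h$ and $\phi_{h'}$ have the same Calabi invariant.
\end{proof}

\subsection{Creases.}

A function $h$ with compact support in $P$ is \emph{creased} if there is a compact domain $N\subset\C^m$ with smooth boundary such that $h$ is smooth on $[0,1]\times N$ and vanishes on $\partial N$ and outside $N$. Smooth Hamiltonians and tents are examples.

\begin{lemma}\label{crease}
Let $h$ be creased. There are smooth Hamiltonians $h^d$, for $d$ a small power of $2$, with $\iint h^d=\iint h$ and $h^d\to h$ uniformly, and constants $k,C$ with the following property. For all $d'<d$ and $|\sigma|\leq1$, the map $\phi_{\sigma h^d}^{-1}\phi_{\sigma h^{d'}}$ is nearly a product of $k$ commutators of size $Cd$, supported in $N$.
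\end{lemma}
\begin{proof}
Let $u$ be a defining function of $N$, positive inside. Cover the part of $\partial N$ met by the support of $h$ with finitely many Darboux boxes $(u,v,z)$, where $v$ is conjugate to $u$. Take them so small that, on each one, an element of $\Ham(P)$ turns $u$ into $\theta_1$ plus a constant. Near $\partial N$, a partition of unity gives $h=\sum h_j$ with $h_j$ supported in the $j$-th box. Put $F_j=\int_0^uh_j\,du=O(u^2)$. Let $\kappa$ be a cut-off equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and set
$$h^d=h-\sum_j\partial_u\big(\kappa(u/d)F_j\big).$$
This function vanishes near $\partial N$, has the same integral as $h$, and tends uniformly to $h$.

The difference $h^{d'}-h^d$ is a sum of \emph{atoms}
$$\partial_u\Big(\big(\kappa(u/\delta)-\kappa(2u/\delta)\big)\,\rho(z)\,F_j\Big),\qquad\delta=d,\ d/2,\dots,2d',$$
where $\rho$ runs over a periodic partition of unity at scale $\sqrt\delta$. Each atom has zero integral at each time. It is supported well inside a \emph{cell}: the product of $\{\delta/8<u<2\delta\}$, of the $v$-interval of its box, and of a cube in $z$ of side proportional to $\sqrt\delta$. Divide the atoms into classes, so that the cells of a class lie in one box and are disjoint. The number of classes can be taken independent of $d$ and $d'$.

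On a cell put $(u,v,z)=(\delta u',v,z_0+\sqrt\delta z')$. This divides the symplectic form and the Hamiltonians by $\delta$, and turns the cell into one of finitely many fixed boxes. Since $h=O(u)$ and $F_j=O(u^2)$, the rescaled $h^d$ and the rescaled atoms meeting the cell are bounded in each $C^l$-norm, uniformly in $d,d'$ and the cell. This includes the atoms of other boxes, because their coordinates $z$ Poisson commute with $u$ and so do not depend on $v$. The number of atoms meeting a cell is bounded.

Cut $[0,1]$ into $q$ equal intervals. On one of them, pass from $\sigma h^d$ to $\sigma h^{d'}$ by adding one class at a time. Adding a class $a$ to a partial sum $f$ multiplies the flow by that of $a\circ\phi_f^t$. For $q$ large, this is a product of disjointly supported maps, one in each cell. After rescaling space and time, each of them has a Hamiltonian with zero integral, supported in a fixed compact set, and of size $O(1/q)$ in each $C^l$-norm. Fix $q$ so that lemma \ref{baire} applies. Commutators in disjoint cells combine into single commutators. So each class and each interval contributes a bounded number of commutators. They are supported in the strip $\{0<u<2d\}$ of one box, which is displaced by a conjugate of $R_{2d}$. Collecting the intervals only conjugates these commutators by flows that preserve $N$.
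\end{proof}

\subsection{Small Hamiltonians.}

\begin{prop}\label{small}
There is $\eta_0>0$, depending only on $m$, such that $c+h$ is reducible whenever $h$ is creased and $\|h\|\leq\eta_0 c$.
\end{prop}
\begin{proof}
\emph{A single tile.} Let $C\subset Q'\subset Q$ be concentric cubes of sides $3,4,8$, with $C$ closed. Identify $Q$ with a polydisc so that $R_{1/2}$ displaces $Q'$. We claim that there is $c_0$ such that $c+h$ is reducible over $Q$ for all $c\geq c_0$ and all $C^\infty$-small $h$ supported in $C$.

Fix a small tent $\tau$, moved into the interior of $C$ by an element of $\Ham(Q)$, and fix a small $d_0$. Put $\sigma=\iint h/\iint\tau$. Lemma \ref{baire} applies to $\phi_{\sigma\tau^{d_0}}^{-1}\phi_h$, and lemma \ref{crease} applies to $\phi_{\sigma\tau^{d_0}}^{-1}\phi_{\sigma\tau^d}$. So $\phi_{\sigma\tau^d}^{-1}\phi_h$ is nearly a product of $k$ commutators supported in $Q'$, with $k$ independent of $h$ and $d$. These have size $1/2$. For $c_0$ large we apply lemma \ref{exchange} and let $d\to0$. This bounds $c+h$ below by a concatenation of $c/2+\sigma\tau$ and of profiles $(c/8k\pm y_1/2)^\bullet$. All of them are conjugate to elementary profiles, which proves the claim.

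\emph{Smooth $h$.} Identify $P$ with a product of rectangles with dyadic sides. Let $\ell$ be a small power of $2$. Take a periodic partition of unity $(\rho_a)$, $a\in\ell\Z^{2m}$, with $\rho_a$ supported in the cube of side $2\ell$ centred at $a$. Sort the points $a$ into $D=8^{2m}$ classes modulo $8\ell$. Cut time into intervals of length $T$, with $c_0\leq cT/D\ell^2\leq2c_0$. On each interval, lemma \ref{calc} splits $c+h$ into $D$ factors
$$\frac cD+\Big(\sum_{a\in\text{class}}\rho_ah\Big)\circ\phi^t,$$
where $\phi^t$ is the flow of the sum of some other classes. They are positive if $\eta_0<1/D$.

Cut such a factor along the tiles of side $8\ell$ centred at the points of its class. Rescale a tile to $Q$ and the time interval to $[0,1]$. The constant becomes $cT/D\ell^2\geq c_0$. As $\ell\to0$, the function $h$ becomes $C^\infty$-close to a constant of modulus at most $2Dc_0\eta_0$. So if $\eta_0$ is small, and then $\ell$ is small, the claim applies to each tile. The incomplete tiles along $\partial P$ carry a constant profile, which is elementary.

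\emph{Creased $h$.} In lemma \ref{crease}, fix $d$ so small that $k\|Cd\,y_1\|\leq c/50$ and $\|h^d\|\leq2\|h\|$. Apply lemma \ref{exchange} to $h^{d'}$ and $h^d$, and let $d'\to0$. The resulting factors are $c/2+h^d$ and elementary profiles. After decreasing $\eta_0$, the smooth case applies to the former.
\end{proof}

\subsection{Proof of theorem \ref{subgraph}.}

\begin{prop}\label{positive}
If $H\geq0$ is smooth and $c>0$, then $c+H$ is reducible.
\end{prop}
\begin{proof}
Convolve $H$ with a narrow tent and take a Riemann sum. This gives translates $\tau_1,\dots,\tau_k$ of tents, supported in $P$, and continuous functions $a_j(t)\geq0$, such that $\|H-\sum a_j\tau_j\|\leq\eta_0c/8$. Choose smooth radial functions $0\leq b_j\leq\tau_j$ with $\|a_j(\tau_j-b_j)\|\leq\eta_0c/8k$.

Cut time into short intervals, and freeze the $a_j$ on each of them. Using lemma \ref{calc}, split off the summands $c/2k+a_jb_j$ one after the other. Each time, the remainder is composed with a flow that is as $C^0$-close to the identity as we wish. So the remainders stay positive, and the last one is $c/2+e$ with $\|e\|\leq\eta_0c/2$. It is reducible by proposition \ref{small}. Since radial functions commute,
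$$\frac c{2k}+a_jb_j\ \succeq\ a_j\tau_j*\Big(\frac c{2k}-a_j(\tau_j-b_j)\Big).$$
The first factor is a tent, and proposition \ref{small} applies to the second.
\end{proof}

The unit cube is a polydisc, and by paragraph \ref{affine} a simple profile is fully packed by an ellipsoid. So theorem \ref{subgraph} follows from proposition \ref{positive} and lemma \ref{calc} i), after a small translation in $s$. We shall need the following variant, for a subgraph with dents in its roof.

\begin{cor}\label{dented}
Let $H$ be smooth, and let $d\geq0$ be a sum of creased functions whose supports have disjoint projections to $P$. If $g=H\#(-d)$ is non-negative, then $c+g$ is reducible.
\end{cor}
\begin{proof}
Cutting $d$ off near the creases gives a smooth $d^0\leq d$, uniformly close to $d$. Then $g^0=H\#(-d^0)\geq g$ is smooth and non-negative. We have $g=g^0\#(-e)$, where $e=(d-d^0)\circ\phi^t_{-d^0}$ is a sum of small creased functions with disjoint supports. Hence $c+g\succeq(c/2-e)*(c/2+g^0)$. Apply proposition \ref{positive} to the second factor, and proposition \ref{small} to each term of $e$ with its share of $c/2$.
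\end{proof}

\section{Joining tents.}\label{joining}

\subsection{Tubes.}

Let $E\subset\C^m$ be an ellipsoid. A \emph{tube} with section $E$ and ratio $\lambda<1$ is a germ of symplectic embedding of $S\ltimes E$ along $\Sigma\times\overline{\lambda E}$. Here $(S,\alpha)$ is an exact symplectic surface, and $\Sigma\subset S$ is a compact contractible union of finitely many discs and arcs. The \emph{area} of the tube is that of $\Sigma$. A neighbourhood of $\Sigma$ contains a disc of this area. So, by \eqref{lift} and \eqref{susp}:
\begin{itemize}
\item[(T1)] Any neighbourhood of a tube of section $E(b)$, ratio $\lambda$ and area $A$ contains $\lambda E(b,A)$.
\end{itemize}
By \eqref{lift} we may assume that $\alpha$ vanishes along the arcs. An arc then gives a \emph{ribbon}: an embedding of an interval times $\overline{\lambda E}$ that pulls the symplectic form back to $\om_0$. A symplectic copy of $\overline{\lambda E}$ in a hypersurface sweeps out a ribbon along the characteristics. The coisotropic neighbourhood theorem, relative to the two ends, gives:
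\begin{itemize}
\item[(T2)] Two disjoint tubes form one tube if they are joined by a ribbon that prolongs an arc of each and is otherwise disjoint from them.
\end{itemize}

A \emph{plug} is a symplectic embedding $p:E\to U$. We consider plugs up to the rotations of the coordinates of $E$, which preserve $\beta_E$.

\begin{definition}\label{filled}
A profile $G$ is $E$-\emph{filled at} $p_1,\dots,p_k$ if, for every $\lambda<1$, there are an approximant $g\ll G$ and a compact set $C\subset U$ with the following property. For every $\delta>0$, the region $\{-\delta\leq s<g+\delta,\ x\in C\}$ contains a tube of section $E$, ratio $\lambda$ and area at least $\lambda|G|/\int\beta_E$. This tube meets $\{s=-\delta\}$ exactly at the ends of $k$ \emph{legs}, that is, of ribbons ending as $\{t=t_j\}\times p_j$, with $t_1<\dots<t_k$.
\end{definition}

We use the following rules without further mention.
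\begin{itemize}
\item[-] The profile $a\beta_E$ is $E$-filled at the inclusion, by paragraph \ref{tents}.
\item[-] If $G\succeq G'$ and $G'$ is filled at some plugs, so is $G$, by lemma \ref{calc}.
\item[-] If $g$ serves for $G$ at $p$, then $g\circ\psi^{-1}$ serves for $G\circ\psi^{-1}$ at $\psi\circ p$.
\item[-] Below the tubes, we can add ribbons of the form (planar curve)$\,\times\,p$. So a leg can be forked, and legs at disjoint plugs can be permuted. In a concatenation, legs of different factors at the same plug can be joined by U-shaped ribbons. This requires the U's to be nested, side by side, or at disjoint plugs.
\end{itemize}

We say \emph{$\eps$-filled} when $E=B(\eps)$, and $\eps$ is always a power of $2$. A \emph{germ} means a germ at $0\in\C^m$ of symplectic embedding. It defines a plug for all small $\eps$. Recall that $\Ham(U)$ is transitive on tuples of germs at distinct points.

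\subsection{Balls.}

The tent $r\beta_r$ generates a full turn. This makes it more symmetric than the others.

\begin{lemma}\label{invariance}
For all $\psi\in\Ham(B(r))$, we have $r\beta_r\succeq r\beta_r\circ\psi$.
\end{lemma}
\begin{proof}
Any approximant of $r\beta_r$ lies below a radial approximant $g$ such that $\phi_g$ is the identity on a prescribed smaller ball. Choose this ball to contain the support of an isotopy $\psi_\mu$ from the identity to $\psi$. All the $g\circ\psi_\mu$ then have the same time-one map.
\end{proof}

\begin{lemma}\label{fan}
Let $m=1$. The tent $2\beta_2$ is $1$-filled at any two disjoint plugs. For a given $\lambda$, the plugs need only be defined on $\overline{B(\lambda)}$.
\end{lemma}
\begin{proof}
Put $\xi=(y-1,s)$, so that $\xi_1d\theta+\xi_2dt$ is a primitive of the symplectic form. The subgraph lies over the triangle with vertices $(-1,0)$, $(-1,2)$, $(1,0)$. Let $\Gamma(v)$ be the path formed by the two sides that avoid the origin, with its corner slightly rounded from inside. Define $R(v)$ by $\langle\Gamma,R\rangle=1$ and $\langle\Gamma',R\rangle=0$. It equals $(-1,0)$ on the first side and $(1,1)$ on the second. The map
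$$(v,\rho,\zeta)\longmapsto\big(\xi,(\theta,t)\big)=\big(\rho\,\Gamma(v),\ \zeta R(v)\big)$$
pulls the primitive back to $\rho\,d\zeta$. Restrict it to a Traynor copy of $\overline{B(\lambda)}$ in the square $(\rho,\zeta)\in(0,1)^2$, on which $\rho/\beta_1$ is bounded below by a number close to $1$. This gives an embedded ribbon.

Over the cones on the two sides, take the coordinates
$$\begin{array}{llll}
\xi=\rho\,(-1,v), & v\in[0,2], & \zeta=-\theta, & u=t,\\
\xi=\rho\,(v,1-v), & v\in[-1,1], & \zeta=t, & u=\theta-t.
\end{array}$$
In both cases the symplectic form is $d\rho\wedge d\zeta+d(\rho v)\wedge du$, and the ribbon is $\{u=0\}$. Put $\rho v=\beta_1v'$. As $v$ ranges over an interval of length $2$ containing $0$, each cone contains the twisted product of a rectangle in $(v',u)$, of area close to $2$, with the Traynor disc. With the ribbon, these two pieces form a tube of area close to $4$. After a small translation in $t$, it lies in $\{0<t<1,\ 0\leq s<2-y\}$.

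The ribbon reaches $\{s=0\}$ at two discs, which project injectively into $\{y<1\}$ and $\{y>1\}$. Near each end it lies in a graph $t=f(s,x)$. Extend $f$ to $s<0$ so that it becomes constant above $s=-\delta$, and follow the characteristics. We obtain two legs at disjoint plugs, which vary in a compact set as $\delta\to0$. In the plane, any two pairs of disjoint closed discs with the same areas differ by a Hamiltonian diffeomorphism. We conclude by lemma \ref{invariance}.
\end{proof}

\begin{lemma}\label{halving}
Let $G$ be $E$-filled at some plugs, with $|G|/\int\beta_E\geq2b_i$. Let $E'$ be obtained from $E$ by halving $b_i$. Then $G$ is $E'$-filled at the restrictions of these plugs.
\end{lemma}
\begin{proof}
First let $m=1$ and $G=a\beta_2$, with $a\geq4$. With $a'=a-4$, write
$$a\beta_2=a'\beta_1+2\beta_2+\tfrac{a'}2(2-y)_{\{1<y<2\}}+2\beta_2+\tfrac{a'}2\,y_{\{0<y<1\}},$$
and concatenate these toric terms in this order. The first term is filled at the inclusion $p_1$. By Traynor's embedding, the third and fifth contain tubes of almost full area, with legs at discs $p_2\subset\{y>1\}$ and $p_3\subset\{y<1\}$. By lemma \ref{fan}, the two balls join $p_1$ to $p_2$ and $p_2$ to $p_3$. So $a\beta_2$ is $1$-filled at the inclusion.

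Take the twisted product of these tubes with the ellipsoid formed by the other axes of $E$. By \eqref{lift} and \eqref{susp}, $a\beta_E$ is $E'$-filled at the inclusion whenever $a\geq2b_i$. After forking, we get such tubes with $k$ legs, lying in the twisted product of $E$ with a neighbourhood of a rectangle with $k$ segments attached.

Now take a tube for $G$, of ratio close enough to $1$. This planar neighbourhood embeds, preserving area, into any neighbourhood of $\Sigma$, with the segments ending along the legs. Lift the embedding by \eqref{lift}. Along the legs the function $S$ is constant, so they are only rotated.
\end{proof}

\subsection{General tents.}

\begin{lemma}\label{simple}
Given a simple profile and $k$ germs at distinct points where it is positive, the profile is $\eps$-filled at these germs for all small $\eps$.
\end{lemma}
\begin{proof}
Let $r$ be a power of $2$. Rescale lemma \ref{fan}, and take its twisted product with a ball of size $r$. This shows that $r\beta_r$ is $E(r/2,r,\dots,r)$-filled at two plugs with distinct centres, and the area is $2r$. By lemma \ref{halving}, it is $\eps$-filled at these two germs. By lemma \ref{invariance}, it is $\eps$-filled at any two germs at distinct points, for $\eps$ small. The bound on $\eps$ is locally uniform in the germs.

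Next let $a\geq(k+2)r$, and let $p_1,\dots,p_k$ be germs at distinct points of $B(r)\setminus\{0\}$. Split $a\beta_r$ into $(a-kr)\beta_r$ and $k$ balls. The first factor is $\eps$-filled at the inclusion $p_0$, by lemma \ref{halving}. The $j$-th ball joins $p_{j-1}$ to $p_j$. So $a\beta_r$ is $\eps$-filled at $p_1,\dots,p_k$, with the same uniformity.

Finally consider $a\beta_r$ on $\Delta(r)\times\T^m$, with $a$ and $r$ arbitrary. Split it into two equal factors. For each factor, cut $\T^m$ into cubes of side $1/q$. Shift the second grid by half a step in each direction, and keep the given germs off the walls. The change of variables $(y_j,\theta_j)\mapsto(y_j/q,q\theta_j)$ turns each cell into the profile $\frac a2\beta_{r/q}$ on $\Delta(r/q)\times(0,1)^m$. Choose $q$ so that $r/q$ is a power of $2$ and $a/2\geq(2^m+k+2)r/q$.

The graph of overlaps between the cells is connected, of valence $2^m$. Choose a spanning tree, and a germ in each of its overlaps, all at distinct points. Pulled back by the Traynor embeddings, these germs converge as the approximation improves. So the previous paragraph shows that each cell is $\eps$-filled at the germs it needs, for all small $\eps$. Join the legs along the tree.
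\end{proof}

We must also handle the plugs produced by the uncontrolled maps $\psi_i$. Let $\tau$ be a tent on a ball $B$. Let $P\Subset B''\Subset B$ be a concentric polydisc and ball, and let $0<c<\min_P\tau$. Fix a germ $p_0$ at a point of $B''$ off the coordinate hyperplanes. A plug with domain $B(\eps)$ is \emph{admissible} if it is $\psi\circ p_0$ for some $\psi\in\Ham(B'')$. Any given germ in $B''$ is admissible for $\eps$ small, and isotopies within $B''$ preserve admissibility.

\begin{prop}\label{hub}
Given $k$, for all small $\eps$ the profile $\tau-c_P$ is $\eps$-filled at any list of $k$ admissible plugs. The approximants can be chosen independently of the list.
\end{prop}
\begin{proof}
Let $e$ be an elementary profile on a ball that is bounded below by a tent on the whole ball. By lemma \ref{elem} it splits into this tent and simple profiles. By lemma \ref{simple}, we can fill each simple factor at one germ, and the tent at all these germs and any others. So $e$ is $\eps$-filled at any given germs at distinct points off the coordinate hyperplanes.

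Choose a ball $B'$ with $B''\Subset B'\Subset B$ and a small $c'>0$. Then $\tau-c_P\succeq e*c'_{B'}$, and the above applies to $e$ and to each fraction of $c'_{B'}$. Fill $e$ at $p_0$. Fix a germ $p_\infty$ in $B'\setminus\overline{B''}$, off the hyperplanes. Cut $c'_{B'}$ into $2k+1$ equal factors, each filled at $p_0$ and $p_\infty$. Their approximants can be taken constant on $B''$, hence invariant under $\Ham(B'')$. So each factor is also filled at $p$ and $p_\infty$, for any admissible $p$. Chain the factors along $p_0,p_\infty,p_1,p_\infty,\dots,p_k,p_\infty$, and fork at each $p_j$.
\end{proof}

Nested U-shaped ribbons now give the following consequence.

\begin{cor}\label{assembly}
Given $k,l$, the following holds for all small $\eps$. Concatenate $\tau-c_P$, in any order, with $k$ profiles, each $\eps$-filled at one admissible plug. The result is $\eps$-filled at any list of $l$ admissible plugs.
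\end{cor}

Proposition \ref{hub} gives the same uniformity in the plugs here. So the corollary applies to factors $T^\bullet$ with $T$ simple and $\psi\in\Ham(P)$, hence to profiles that are reducible over $P$. The bound on $\eps$ depends on the list of simple profiles, and not on the maps $\psi$.

\section{Existence of lens decompositions.}\label{lenssec}

Let $W$ be as in theorem \ref{lenses}. By Hopf's theorem it carries a nowhere vanishing vector field $V$ that points outwards along $\partial W$. We choose $V$ and a compatible metric so that $V$ has unit length and is normal to $\partial W$. Backward orbits never leave $W$.

\subsection{Layerings.}

Consider finitely many discs $D_j$ transverse to $V$, of two kinds. \emph{Inner} discs are disjoint from each other and from $\partial W$. \emph{Boundary} discs lie in $\partial W$ and may overlap. A \emph{visit} is a passage of an orbit through one of the discs. The visits of an orbit are ordered by time, and by the index $j$ on $\partial W$.

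A \emph{layering} assigns to each visit a segment $[a_j,b_j]$ of the orbit, possibly a point, which depends smoothly on the point of $D_j$. The segments must follow each other in the order of the visits, and cover the orbit. As the point moves in $D_j$, the ends of the segment describe two hypersurfaces, the \emph{floor} $F_j$ and the \emph{roof} of the $j$-th layer. Layerings form a convex set, for the time parameter on the orbits.

Let $\chi_j:D_j\to[0,1]$ be smooth compactly supported weights. Assume that every backward orbit meets, in bounded time, the interior of a set $\{\chi_j=1\}$ on an inner disc. Assume also that the weights of the boundary discs have a positive sum on $\partial W$. For an inner visit at time $t_j$, let $a_j$ be the end $b$ of the segment of the previous visit, and put
\begin{equation}\label{layer}
b_j=\chi_j\,t_j+(1-\chi_j)\,a_j.
\end{equation}
The recursion stops at the last visit of weight $1$, so $a_j$ and $b_j$ are smooth. On an orbit that reaches $\partial W$, a last segment of positive length remains. We share it among the boundary visits in proportion to their weights. This defines a layering. Since $a_j<t_j$ for inner visits, the $j$-th layer has positive thickness exactly where $\chi_j>0$.

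\subsection{Proof of theorem \ref{lenses}.}

Choose Darboux charts $(s,t,x)$ centred at the points $p$ of $W$, from a $C^\infty$-bounded family, unitary at $p$ and with $\partial_s=V(p)$. Multiply the symplectic form and the metric by a large power of $2$, and dilate the charts accordingly. On bounded sets, the picture becomes $C^\infty$-close to the following flat one: $V=\partial_s$, the boundary is $\{s=0\}$ in the charts centred on it, and the changes of charts are isometries preserving $\partial_s$ and $\partial_t$.

We fix a radius $L$, large in terms of $n$, then a small $\eta$, and then the dilation. Constants $C$ depend only on $n$. The disc centred at an interior point is $\{s=0,\ |(t,x)|<L\}$. The disc centred at a boundary point is the corresponding part of $\partial W$.

For the boundary discs, take as centres a maximal $\frac14$-separated subset of $\partial W$. For the inner discs, choose points at distance at least $\eta$ from $\partial W$, each outside the boxes $\{|s|<\eta,\ |(t,x)|<\frac14\}$ of the previous ones, for as long as possible. By a volume count, each box $\{|s|<100\eta,\ |(t,x)|<10L\}$ contains at most $C$ of them. Move them in turn along $V$, by at most $\eta/2$, so that nearby discs differ in height by at least $\eta/C$. For a large dilation the inner discs are then disjoint. By maximality, every backward orbit meets one of them within distance $\frac13$ of its centre, after a time between $\eta$ and $5\eta$.

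Let $\chi_j$ be a fixed radial function, equal to $1$ up to radius $\frac12$ and positive exactly on the open unit disc. Formula \eqref{layer} expresses each floor and each roof through at most $C$ visits. Their times are $O(\eta)$ in $C^2$-norm, and their weights are bounded in $C^2$-norm. So in the $j$-th chart, the floor and the roof are graphs over $(t,x)$ of $C^2$-norm $O(\eta)$. The closures $L_j$ of the parts of positive thickness are therefore lenses. They cover $W$ and have disjoint interiors. \hfill$\square$

\medskip
We record two more properties. First, straighten the floor by \eqref{straight}. Then $L_j$ is the closure of the subgraph of a smooth $H_j\geq0$, supported in $(-2,2)\times P$ for a fixed polydisc $P$. We fix a concentric ball $B\Supset P$. For $L$ large, the box $[-5,5]\times\overline B$ lies well inside the floor.

Second, call \emph{edge} of $L_j$ the part of $F_j$ over the boundary of the unit disc.

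\begin{lemma}\label{edges}
Each characteristic of a floor meets the edges in finitely many points.
\end{lemma}
\begin{proof}
The characteristics are $C^2$-close to lines parallel to $\partial_t$. Project one of them along $V$ to a nearby disc $D_j$. The squared distance to the centre is strictly convex along the projection, so it takes the value $1$ at most twice.
\end{proof}

\section{Proof of theorem \ref{main}.}\label{proofsec}

\subsection{Removing the Euler characteristic.}

If $\chi(M)\geq0$, remove $\chi(M)$ small disjoint balls from $M$. The remainder is connected and has Euler characteristic zero.

If $\chi(M)<0$, let $\Sigma$ be a connected planar Liouville surface with $\chi(\Sigma)=\chi(M)$. Let $\Sigma_a$, $0<a\leq1$, be its image under the contracting Liouville flow, with $a$ times its area. Choose a smooth function $f$ that vanishes on $(0,\frac12]$, has positive derivative on $(\frac12,1]$, and satisfies $f(1)=r$. Let $F$ be the function on $\Sigma$ equal to $f(a)$ on $\partial\Sigma_a$ and to $0$ on $\Sigma_{1/2}$. Then
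$$X_\Sigma=\{(p,x)\in\Sigma\times\C^m,\ F(p)+y\leq r\}$$
is a smooth compact domain, homotopy equivalent to $\Sigma$. If $\Sigma$ and $r$ are small, it embeds into a Darboux chart of $M$, with connected complement. The Liouville flow identifies its interior with $\mathring\Sigma\ltimes_wB(r)$, where $w=f^{-1}(r-y)$.

Make the same construction with a disc $D$ of the same area. Then $X_D$ is a smooth contractible domain. Cutting $\Sigma$ along arcs gives an area-preserving embedding $\mathring D\to\Sigma$ of full measure, which extends smoothly to a boundary arc. By \eqref{lift}, the interior of $X_D$ embeds into $X_\Sigma$ with full measure, and the embedding extends smoothly to an open piece of the boundary. Both $M\setminus \mathring X_\Sigma$ and the complement of a small ball in $X_D$ have Euler characteristic zero.

In all cases, $M$ is, up to measure zero, a disjoint union of round balls and of the interiors of at most two manifolds to which section \ref{lenssec} applies. These pieces are linked to each other by open parts of their boundaries. We decompose the latter manifolds into lenses, with the same dilation.

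\subsection{Contacts and windows.}

Call a visit to $D_j$ \emph{marked} if its floor point lies in the box $[-4,4]\times\overline B$ of $F_j$. Unmarked visits have thickness zero. Two lenses are \emph{in contact} at a point $q$ if they have consecutive marked visits on an orbit, $q$ is the common end of the two segments, and none of the visits involved is on the boundary of a box. The roof of one and the floor of the other then coincide near $q$. Contacts across the common boundary of two pieces are defined likewise, with the last marked visits.

The graph of contacts, on the lenses and the balls, is connected. Indeed, every point lies in a flow box of $V$ all of whose orbits cross the interior of one same lens, and the generic orbits of the box link this lens to all the lenses that meet the box. Choose a spanning tree, and a generic contact point for each of its edges. Enlarge the boxes slightly, to $[-4-\gamma,4+\gamma]\times\overline{B^+}$, without marking new visits at the contact points.

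We now treat the lenses in turn, and work in the straightened chart of $L_i$. By lemma \ref{edges}, for each $x\in\overline B$ there is $t\in(-3,-2)$ such that the point $(t,x)$ of $F_i$ avoids the edges, the contact points, and the transversals already chosen for other lenses. By compactness, we get finitely many transversals $\{t_w\}\times\overline{B_w}$ that avoid these sets, with distinct times $t_w$. Here $B_w\subset B^+$ is a ball centred at a point of $\overline B$. We choose concentric polydiscs $P'_w\Subset P_w\Subset B_w$ such that the $P'_w$ cover $\overline B$.

Once all transversals are chosen, thicken them to \emph{windows} $J_w\times\overline{B_w}$. The intervals $J_w$ are short compared with the distances between the transversals, and with their distances to the edges and contact points.

A window of $L_i$ avoids the edges. So it lies in the roof of some lens $L_k$, where the latter has positive thickness, and all the layers between $L_k$ and $L_i$ have thickness zero near it. Let $\tau_w$ be the tent of small height $\sigma$ on $B_w$, and let $\kappa_w(t)\geq0$ be a bump of integral $1$ supported in $J_w$. Take a smooth radial function $0\leq\tau'_w\leq\tau_w$, close to $\tau_w$, vanishing near $\partial B_w$, and with gradient $O(\sigma)$. Push the floor of $L_i$, the roof of $L_k$ and the layers in between down to the graph
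$$s=-\kappa_w(t)\,\tau'_w(x).$$
For $\sigma$ small this is again a layering. In it, $L_i$ has received from $L_k$ almost all of the tent $\tau_w$.

\subsection{The profile of a lens.}

Fix a lens, with Hamiltonian $H$. It is affected by three kinds of windows: its own, those cut into its roof, and those where it has thickness zero and is only pushed down. Its new floor is the graph of a function $f$ that comes from the first and third kinds. This function has $C^1$-norm $O(\sigma)$, uniformly in the choice of the $\tau'_w$. So its flow $\Psi^t$ moves points by $O(\sigma)$. Straighten the new floor by \eqref{straight}.

Cut $[-4,4]$ into short intervals, among which are the $J_w$ of the lens. Over each interval, the windows have disjoint projections to the cross-section, and those of the third kind project away from the support of $H$. For $\sigma$ small, the new profile is therefore at least a concatenation
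\begin{equation}\label{profile}
(\tau'_1\circ\Psi_1)*\dots*(\tau'_k\circ\Psi_k)*(g_1\circ\Psi'_1)*\dots*(g_l\circ\Psi'_l).
\end{equation}
The maps $\Psi_w$ and $\Psi'_j$ are values of $\Psi^t$. The $g_j$ are the time slices of $H$, with the \emph{whole} tents $\tau_w$ of the second kind removed from the roof. They do not depend on the $\tau_w'$.

The side $J_w\times\partial B_w$ of a window is a union of characteristics of the roof in which it lies. So each $g_j$ has the form $H\#(-d)$ of corollary \ref{dented}. Summed over all lenses, the masses of the $\tau_w$ and of the $g_j$ give the total volume of the lenses.

Choose a concentric ball $B''\Subset B$ that contains $\overline P$ and meets each $B_w$. We also ask that, for each contact point of the lens, $B''$ contain the position at $t=-4$ of the characteristic through it, on the original floor or roof. These choices do not depend on $\sigma$, which we now fix small enough.

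\begin{prop}\label{onelens}
For all small $\eps$ and all $\lambda<1$, the following holds if the $\tau'_w$ are close enough to the $\tau_w$, whatever the maps $\Psi^t$ are. The profile \eqref{profile} has an approximant that carries tubes as in definition \ref{filled}, with section $B(\eps)$, ratio $\lambda$, and area at least $\lambda(\sum|\tau_w|+\sum|g_j|)/\int\beta_\eps$. They have one leg for each contact point, at any prescribed plugs that are admissible in $B''$.
\end{prop}
\begin{proof}
We first extract from the windows a thin tent over the whole of $B$. Fix $0<c_w<\min_{P_w}\tau_w$, and let $R$ be the tent on $B$ of height $\sigma'\ll\min c_w$. Let $(\rho_w)$ be a partition of unity on $\overline B$ subordinate to the $P'_w$. Put
$$R_w=(\rho_wR)\circ\phi^t_{\sum_{v>w}\rho_vR},\qquad \widetilde R_w=R_w\circ\phi^t_{R_w}.$$
These flows are smooth on $\overline B$ and preserve $\partial B$. So $\widetilde R_w$ is creased, of size at most $\sigma'$, and supported near $P'_w$. By proposition \ref{small}, the profile $(c_w)_{P_w}-\widetilde R_w$ is reducible over $P_w$.

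Let $R'$ be obtained by cutting $R$ off near $\partial B$, with gradient $O(\sigma')$, and define $R'_w,\widetilde R'_w$ by the same formulas. The flows change the distance to $\partial B$ by a bounded factor, so $\widetilde R'_w\to\widetilde R_w$ uniformly as $R'\to R$. By lemma \ref{calc},
$$R'_1*\dots*R'_k\sim R'.$$

Split $\tau_w$ into $\tau_w-(c_w)_{P_w}$ and $(c_w)_{P_w}$, and take approximants. After composition with $\Psi_w$, the second one is constant near the support of $R'_w$. So lemma \ref{calc} splits off $R'_w$, and subtracts $\widetilde R'_w$ from this constant. Near the support of $\widetilde R'_w$, the map $\Psi_w^{-1}$ agrees with an element of $\Ham(P_w)$, obtained by cutting off its $C^0$-small isotopy. Hence $\tau'_w\circ\Psi_w\succcurlyeq(A_w\circ\Psi_w)*R'_w$, where $A_w$ is as good an approximant as we wish of
$$\big(\tau_w-(c_w)_{P_w}\big)*\big((c_w)_{P_w}-\widetilde R_w\big)^\bullet,$$
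and the bullet refers to $\Ham(P_w)$. By corollary \ref{assembly} on $B_w$, this profile is $\eps$-filled at a fixed germ in $B_w\cap B''$.

Move the factors $R'_w$ to the right of all the $A_v$, and merge them into $R'$. This composes the $A_v$ with flows that move points by $O(\sigma')$. Their plugs have thus been moved by isotopies of size $O(\sigma)+O(\sigma')$, and remain admissible in $B''$.

Now fix $0<c<\min_PR$, and split $R$ into $R-c_P$ and $l$ copies of $(c/l)_P$. Near the support of $g_j$, the inverse of $\Psi'_j$ agrees with an element of $\Ham(P)$. So the constants commute with the last $l$ factors of \eqref{profile}, and combine with them into profiles $((c/l)_P+g_j)^\bullet$. These are reducible over $P$ by corollary \ref{dented}. We are left with $R-c_P$ and a fixed finite list of profiles, each filled at a plug that is admissible in $B''$. Apply corollary \ref{assembly} on $B$.

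The bound on $\eps$ depends only on the tents, the constants, the germs and the lists of simple profiles. All of these were fixed before $\lambda$. Given $\lambda$, we choose the approximants of the final factors first, then $R'$ and the $\tau'_w$.
\end{proof}

The same conclusion holds for the round balls. Cut along $\{\theta_n=0\}$, a ball is the subgraph of $r\beta_r$, whose roof lies in the boundary sphere. Corollary \ref{assembly} applies to $r\beta_r\succeq(r\beta_r-c_P)*c_P$, for a small polydisc $P$.

\subsection{End of the proof.}

Fix $\eps$ small enough for all lenses and balls, and let $\lambda<1$. Choose the $\tau'_w$ and the approximants $g$ by proposition \ref{onelens}.

The tubes need some room where the layers have thickness zero. Build a second layering from weights $\chi^+_j$ that are positive on a neighbourhood of the enlarged boxes, and vanish near the unmarked visits at the contact points. Replace our layering by a convex combination of the two, with a very small coefficient on the second. The layers are then disjoint open sets. After straightening the floor, each one contains the subgraph of a function $G'$ that is positive on the enlarged box and close to the previous profile. So $G'>g+3\delta$ there, for some $\delta>0$. Translating the tubes by $2\delta$ in $s$, we get disjoint tubes in all the layers, with legs coming down to $s=\delta$. The same translation works in the balls.

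It remains to join the legs. At each contact point, let a short ribbon of section $B(\eps)$ cross the common wall, and continue it on both sides.

On the side where the wall is a floor, let the ribbon run along $\{s=\delta/2\}$. On the side where it is a roof, let it run backwards in $t$ along a hypersurface just below the roof, and above the tube, until $t<-4$. There it descends to a level $s=\mathrm{const}$, makes a U-turn, and comes back along $\{s=\delta/2\}$. In a ball, this U-turn takes place near $t=0$, before the tube begins.

In both cases the ribbon ends as a horizontal line times a plug. Shrink the dents and the convex combination continuously to zero. This isotopes the plug, within a small neighbourhood in $B''$, to a germ that depends only on the contact point. So the plug is admissible if $\eps$ was chosen small enough. The contact points are generic and $\sigma$ is small, so the ribbons are disjoint. Take the legs of the tubes at these plugs, and join them to the ribbons.

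By (T2), we obtain one tube in the interior of $M$, of section $B(\eps)$ and ratio $\lambda$. Its area is at least
$$\lambda\,\frac{\mathrm{Vol}(M)}{\int\beta_\eps}=\lambda A,\qquad\text{where } A=\eps^{1-n}\int_M\om^n.$$
By (T1), $M$ contains $\lambda E(\eps,\dots,\eps,\lambda A)$. Since $\eps$ does not depend on $\lambda$, theorem \ref{main} is proved. \hfill$\square$

\section{Application to packing stability.}

Packing stability was discovered by Biran \cite{Bi1} for closed rational $4$-manifolds. The problem of its range of validity is raised in \cite{CHLS} and \cite[\S13]{Sc2}. We combine theorem \ref{main} with the following result, where the axes of ellipsoids are listed in increasing order.

\begin{thm*}[Buse--Hind {\cite[Theorem 1.1]{BH2}}]
For every ellipsoid $E(b_1,\dots,b_n)$ there is a constant $S$ with the following property. If $a_n/a_1>S$ and $a_1\cdots a_n\leq b_1\cdots b_n$, then $\lambda E(a_1,\dots,a_n)$ embeds symplectically into $E(b_1,\dots,b_n)$ for all $\lambda<1$.
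\end{thm*}

\begin{cor}\label{stab}
Let $M$ be a compact connected symplectic manifold, possibly with smooth boundary.
\begin{itemize}
\item[i)] There is $S$ such that $M$ is fully packed by every ellipsoid $E(a_1,\dots,a_n)$ of the same volume with $a_n/a_1>S$.
\item[ii)] For every ellipsoid $E$ and all large $k$, $M$ is fully packed by $k$ equal dilates of $E$. In particular it is fully packed by $k$ equal balls.
\end{itemize}
\end{cor}
\begin{proof}
For i), compose the embeddings of Buse and Hind with those of theorem \ref{main}. For ii), view $E(a_1,\dots,a_{n-1},ka_n)$ as a subgraph as in paragraph \ref{tents}, and cut time into $k$ equal intervals. This packs it fully by $k$ copies of $E(a_1,\dots,a_n)$, and i) applies for $k$ large.
\end{proof}

\end{document}
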